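\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,paralist,xspace}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\Painter}{\textsc{Painter}\xspace}
\newcommand{\Drawer}{\textsc{Drawer}\xspace}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\capa}{cap}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\supp}{supp}
\newcommand{\boldsection}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\algobox}[1]{\smallskip\noindent\fbox{\parbox{0.97\textwidth}{\small #1}}\smallskip}

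\title{Cliques and Periodic Trees are the Only Obstructions\\ to Online Coloring}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the unavoidable induced subgraphs of graphs with large online chromatic number. They are cliques and \emph{periodic trees}: complete rooted trees in which every vertex is joined to its descendants at distance $1$ modulo some $m\ge 2$. This characterizes the hereditary classes that can be colored online with a bounded number of colors, and it makes online $\chi$-boundedness decidable for any finite set of forbidden induced subgraphs. It also shows that randomization, knowledge of the graph and unlimited computation cannot turn an unbounded number of colors into a bounded one.
\end{abstract}

\section{Introduction}\label{sec:intro}

An online coloring algorithm receives the vertices of a graph one at a time, each with its edges to the earlier vertices. It must give each vertex a final color at once, different from the colors of its neighbors. Following Böhm and Veselý~\cite{BV}, we call the algorithm \Painter and the adversary who chooses the order \Drawer. Unless stated otherwise, \Painter is deterministic.

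\begin{definition}
The \emph{online chromatic number} $\chi^O(G)$ is the least number of colors with which \Painter, knowing $G$ up to isomorphism, can color $G$ in every order.
\end{definition}

Computing $\chi^O$ exactly is PSPACE-complete~\cite{BV}. This leaves open a more basic question: what makes a graph hard to color online? We show that there is a short and explicit answer.

\begin{definition}
Let $k,m\ge2$. The vertices of the \emph{periodic tree} $T_{k,m}$ are the nodes of the complete $k$-ary tree of height $k$. Two nodes are adjacent if one is an ancestor of the other and their distance in the tree is $1$ modulo $m$. We denote by $\cG_k$ the class of graphs containing none of
\[
K_k,\ T_{k,2},\ T_{k,3},\ \dots,\ T_{k,k}
\]
as an induced subgraph.
\end{definition}

\begin{theorem}\label{thm:main}
For every $k\ge2$ there are a number $f(k)$ and a polynomial-time online algorithm that colors every graph in $\cG_k$ with at most $f(k)$ colors, without knowing the graph in advance. Conversely, every graph $G\notin\cG_k$ has $\chi^O(G)\ge\lfloor k/2\rfloor$.
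\end{theorem}

A class of graphs is \emph{hereditary} if it is closed under induced subgraphs. It is \emph{online $\chi$-bounded} if one online algorithm colors its members with a number of colors bounded in terms of their clique number. Let $\cT_m$ consist of the induced subgraphs of the graphs $T_{k,m}$, $k\ge2$, and let $\cT_\infty$ be the class of forests.

\begin{corollary}\label{cor:classes}
Let $\cC$ be a hereditary class.
\begin{compactenum}[(a)]
\item $\cC$ can be colored online with a bounded number of colors if and only if it contains neither the class of complete graphs nor any of $\cT_2,\cT_3,\dots,\cT_\infty$. No class on this list contains another.
\item $\cC$ is online $\chi$-bounded if and only if it contains none of $\cT_2,\cT_3,\dots,\cT_\infty$.
\item Both properties are decidable when $\cC$ is given by finitely many forbidden induced subgraphs.
\end{compactenum}
\end{corollary}

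\begin{corollary}\label{cor:graphs}
There is a function $g$ with the following properties.
\begin{compactenum}[(a)]
\item One online algorithm colors every graph $G$ with at most $g(\chi^O(G))$ colors.
\item For every fixed $q$, the cases $\chi^O(G)\le q$ and $\chi^O(G)>g(q)$ can be distinguished in polynomial time.
\item If a randomized algorithm that knows $G$ uses at most $q$ colors in expectation on every fixed order of $G$, then $\chi^O(G)\le g(q)$.
\end{compactenum}
\end{corollary}

Our proof uses compactness. It gives no explicit bound on $f$, on $g$, or on the degree of the polynomial in Theorem~\ref{thm:main}.

\boldsection{Examples.}
For $m\ge k$ the graph $T_{k,m}$ is just the $k$-ary tree. At the other extreme, $T_{k,2}$ is a bipartite graph with no induced $P_6$. In general, reducing depths modulo $m$ maps $T_{k,m}$ onto a cycle of length $m$ (an edge if $m=2$), and $T_{k,m}$ is triangle-free. It is hard to color online because \Drawer can reveal it from the leaves upwards, and a revealed subtree does not tell \Painter its depth.

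The top three levels of any periodic tree induce a tree. So every tree of radius two belongs to all the classes $\cT_m$, and forbidding it gives an online $\chi$-bounded class.

\boldsection{History.}
Forests need an unbounded number of colors online~\cite{Bean,GL88}. Gyárfás and Lehel proved the same for $P_6$-free bipartite graphs~\cite{GL88}, and showed that $P_5$-free graphs are online $\chi$-bounded~\cite{GL91}. Kierstead, Penrice and Trotter~\cite{KPT} extended the latter result to every forbidden tree of radius two. This settled the case of one forbidden tree, and Corollary~\ref{cor:classes} extends their theorem to all hereditary classes.

The online chromatic number goes back to Gyárfás and Lehel~\cite{GL90}. Gyárfás, Király and Lehel~\cite{GKL} proposed measuring algorithms against it, which leads to the question answered by Corollary~\ref{cor:graphs}(a). Positive answers were known for forests~\cite{GL90}, graphs of girth at least five~\cite{GKL}, and bipartite graphs with no induced $P_7$~\cite{BCP} or $P_9$~\cite{MW}. Micek and Wiechert~\cite{MW} list the question as open even for bipartite graphs. Their result is the closest in form to ours: whenever their algorithm uses many colors, it finds a large member of an explicit $P_6$-free family.

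On the complexity side, Kudahl~\cite{Kudahl} proved PSPACE-completeness of $\chi^O$ in the presence of precolored vertices, and Böhm and Veselý~\cite{BV} removed the precoloring.

\boldsection{Related work.}
The ordinary chromatic number has no analogue of Theorem~\ref{thm:main}, because graphs of arbitrarily large girth can have large chromatic number. According to a recent preprint of Fei, Minzer and Wang~\cite{FMW}, the offline analogue of the problem in Corollary~\ref{cor:graphs}(b) is NP-hard already for $q=3$.

Gyárfás~\cite{Gyarfas} and Sumner~\cite{Sumner} conjectured that large chromatic number forces a large clique or any given induced tree. Nguyen, Scott and Seymour~\cite{NSS} obtained a rooted tree with no extra edges between ancestors and descendants. Since $\chi\le\chi^O$, Theorem~\ref{thm:main} gives a tree in which \emph{all} extra edges join ancestors to descendants. We neither use nor prove the conjecture.

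We borrow two ideas. Coloring around a maximal family of bounded-size templates comes from the radius-two theorems~\cite{KP,KPT}. Recording the set of colors on the neighbors of a vertex is the classical way to pass from arc colorings to vertex colorings~\cite{HE}.

\boldsection{Proof outline.}
The lower bound is an adaptation of the strategy for forests, so almost all the work goes into the algorithm. Section~\ref{sec:recolor} shows that we may let \Painter revise its decision about each vertex a bounded number of times. This allows it to react to structures that appear after a vertex has arrived.

In Section~\ref{sec:limit} we assume that the theorem fails and pass to a limit class $\cU$. Forbidding any one member of $\cU$ would let \Painter win. As a consequence, any connected member of $\cU$ can be attached at every vertex of any other.

In Section~\ref{sec:template} we use this symmetry and two extremal choices to construct a graph $F\in\cU$. In Section~\ref{sec:coloring} we show that well-separated copies of $F$ interact like the vertices of a graph of bounded degree. \Painter can then avoid monochromatic copies of $F$, which is a contradiction.

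Throughout, a \emph{copy} of $F$ in $G$ is an embedding of $F$ as an induced subgraph, and $G$ is \emph{$F$-free} if it has none. We write $u\sim v$ for adjacency and $N(v)$ for the set of neighbors of $v$. Two vertex sets, not necessarily disjoint, are \emph{anticomplete} if no vertex of one is adjacent to a vertex of the other.

\begin{definition}
A class is \emph{tame} if one polynomial-time online algorithm colors all its members with a bounded number of colors.
\end{definition}

\section{Removing recoloring}\label{sec:recolor}

\begin{lemma}\label{l:recolor}
Let $\cC$ be a hereditary class. Suppose that, while any graph from $\cC$ is presented, \Painter can maintain in polynomial time a \emph{state} for each vertex, taken from a fixed finite set, so that:
\begin{compactitem}
\item each vertex changes its state a bounded number of times;
\item at the end of each round, the vertices in state $s$ induce an $F_s$-free graph, where $F_s$ is a fixed connected graph for which the $F_s$-free members of $\cC$ form a tame class.
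\end{compactitem}
Then $\cC$ is tame.
\end{lemma}

We first deal with a single change of state. Fix a connected graph $F$ for which the $F$-free members of $\cC$ form a tame class, and consider the following \emph{retirement game} on a graph from $\cC$. In each round some vertices arrive, and then some vertices, old or new, are \emph{retired}. A retired vertex stays in the graph and receives a permanent \emph{label} from a fixed finite set. Adjacent retired vertices have different labels. At the end of the round \Painter colors the new vertices.

The game has \emph{radius} $d$ if, at the end of every round, each vertex of each copy of $F$ is within distance $d$ of a retired vertex, with distance measured inside the copy.

\begin{claim}\label{c:retire}
For each fixed radius and number of labels, \Painter can properly color all vertices in the retirement game in polynomial time with a bounded number of colors.
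\end{claim}

\begin{proof}
We use induction on $d$, for all numbers of labels at once. Vertices retired in the round of their arrival are colored by their labels, using a separate palette. If $d=0$, the remaining vertices induce an $F$-free graph, since the last vertex of a copy is retired on arrival. So they can be colored too.

Let $d\ge1$. For an unretired vertex $x$, let $S(x)$ be the set of labels on its retired neighbors. This set only grows. For each set $S$ of labels, \Painter runs an auxiliary game. A vertex $x$ arrives in game $S$ in the first round at whose end it is unretired with $S(x)=S$. It is retired in game $S$ in the round in which this ceases to hold. If $x$ is retired in the original game in that round, it keeps its original label. Otherwise $x$ arrives in a game $S'\supsetneq S$, and its label in game $S$ is the pair formed by $S'$ and its color in game $S'$.

We check that game $S$ has radius $d-1$. Take a copy of $F$ in this game and a vertex $x$ of the copy that is not retired in game $S$. The copy contains a path of length at most $d$ from $x$ to a vertex $w\ne x$ retired in the original game. Since $w$ arrived in game $S$, every label in $S$ occurs on a neighbor of $w$. Thus the label of $w$ is not in $S$. The vertex preceding $w$ on the path has a neighbor with this label, so it has been retired in game $S$. It is within distance $d-1$ of $x$.

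\Painter processes the games in decreasing order of $|S|$. By downward induction on $|S|$, game $S$ has a bounded number of labels, distinct on adjacent vertices, and so it is colored with a bounded number of colors. Finally, a vertex that is unretired after its first round arrives in some game $S$ in that round. It receives the pair formed by $S$ and its color in that game. This coloring is proper, and the total number of auxiliary games is bounded.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:recolor}]
By including the number of past changes in the state, we may assume that the states are $1,\dots,p$ and that they only increase. Let $V_s$ be the growing set of vertices in state at least $s$. We show by downward induction that \Painter can properly color $V_s$ with a bounded number of colors, coloring each vertex when it enters $V_s$.

The set $V_{p+1}$ is empty. To color $V_s$, retire a vertex when it enters $V_{s+1}$ and label it by its color there. Every copy of $F_s$ in $V_s$ contains a retired vertex. As $F_s$ is connected, Claim~\ref{c:retire} applies with radius $|V(F_s)|$. The case $s=1$ is the lemma.
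\end{proof}

\section{Construction of a limit class}\label{sec:limit}

Until Section~\ref{sec:main} we fix $k$ and assume, for a contradiction, that $\cG_k$ is not tame. Let $\omega$ be least such that the graphs in $\cG_k$ with clique number at most $\omega$ do not form a tame class. Call this class $\cC_0$.

Enumerate all finite graphs as $F_1,F_2,\dots$. If the $F_n$-free members of $\cC_{n-1}$ do not form a tame class, let $\cC_n$ consist of them. Otherwise let $\cC_n=\cC_{n-1}$. Every $\cC_n$ is hereditary and is not tame. Put $\cU=\bigcap_n\cC_n$, and call a connected member of $\cU$ a \emph{host}. Since edgeless graphs form a tame class, $K_2$ is a host.

\begin{lemma}\label{l:limit}\leavevmode
\begin{compactenum}[(a)]
\item For every $s$ and all large $n$, each graph in $\cC_n$ with at most $s$ vertices lies in $\cU$.
\item For every $F\in\cU$ and all large $n$, the $F$-free members of $\cC_n$ form a tame class.
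\item Let $F,F'$ be hosts and $v\in V(F)$. Some host contains a copy of $F'$ each of whose vertices is the image of $v$ in a copy of $F$.
\end{compactenum}
\end{lemma}

\begin{proof}
Part (a) holds because there are finitely many graphs on at most $s$ vertices. Part (b) holds because $F$ was not forbidden at its turn.

Suppose that (c) fails. A graph containing the required configuration has a connected induced subgraph of bounded size that contains it. By (a), for large $n$ no graph in $\cC_n$ contains it. When such a graph is presented, let a vertex be in state $1$ until it is the image of $v$ in a copy of $F$, and in state $2$ from then on. The vertices in state $1$ induce an $F$-free graph and those in state $2$ induce an $F'$-free graph. By (b) and Lemma~\ref{l:recolor}, the class $\cC_n$ is tame for large $n$, a contradiction.
\end{proof}

\subsection{Towers}

Periodic trees are awkward to build one level at a time. We replace them by a looser structure with the same self-similarity.

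Given a \emph{branching} $b\ge2$, let $\Sigma_h$ be the set of sequences $(j_1,s_1)\cdots(j_d,s_d)$ with $d\ge0$, with $h\ge j_1>\dots>j_d\ge1$, and with $s_i\in\{1,\dots,b\}$. We call the sequences \emph{nodes} and the numbers $j_i$ \emph{levels}. The \emph{root} is the empty sequence, and the \emph{parent} of another node is obtained by deleting its last term.

\begin{definition}
A \emph{tower of height $h$} in $G$ is a map $t\colon\Sigma_h\to V(G)$, not necessarily injective, with the following properties.
\begin{compactenum}
\item The images of a node and its parent are adjacent.
\item The images of nodes $\sigma(j,s)\tau$ and $\sigma(j,s')\tau'$ with $s\ne s'$ are not adjacent.
\item There is a set $\Pi\subseteq\Sigma_h$ such that, for every node $\sigma\tau$, we have $t(\sigma)\sim t(\sigma\tau)$ if and only if $\tau\in\Pi$.
\end{compactenum}
The pair $(h,\Pi)$ is the \emph{pattern} of $t$.
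\end{definition}

\begin{observation}\label{o:join}
Let $t_0,\dots,t_b$ be towers of height $h$ with the same pattern. Suppose that $t_1,\dots,t_b$ are pairwise anticomplete and that their roots are adjacent to the root of $t_0$. Then $t(\sigma)=t_0(\sigma)$ and $t((h+1,s)\sigma)=t_s(\sigma)$, for $\sigma\in\Sigma_h$, define a tower of height $h+1$.
\end{observation}

Indeed, the first two properties are immediate. The third holds because a suffix $\tau$ that starts at level $h+1$ occurs only with $\sigma$ empty. We call $t$ the \emph{join} of $t_0,\dots,t_b$.

\begin{observation}\label{o:injective}
Let $K\ge2$. Map the complete $K$-ary tree of height $K+1$ to a graph so that each node is adjacent to its parent and incomparable nodes are not adjacent. Then the map is injective on the nodes of depth at most $K$.
\end{observation}

\begin{proof}
Let $x\ne y$ be such nodes, named so that $y$ is not an ancestor of $x$. Some child of $x$ is incomparable with $y$. Its image is adjacent to the image of $x$ and not to that of $y$.
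\end{proof}

\begin{lemma}\label{l:tower}
There are $H$ and $b$ such that no graph in $\cG_k$ contains a tower of height $H$ and branching $b$.
\end{lemma}

\begin{proof}
Suppose not. For a set $D$ of positive integers, let $T(K,D)$ be the graph on the complete $K$-ary tree of height $K$ in which an ancestor and a descendant are adjacent when their distance lies in $D$, with no other edges.

Given $K\ge2$, take a tower in a graph from $\cG_k$, with $H$ large in terms of $K$ and $b$ large in terms of both. The product Ramsey theorem~\cite{GRS} says that a two-colored product of a fixed number of sufficiently large sets contains a monochromatic product of subsets of any prescribed size. Apply it once for each decreasing sequence of levels. We obtain sets $B_1,\dots,B_H$ of size $K$ such that, for $s_i\in B_{j_i}$, membership of $(j_1,s_1)\cdots(j_d,s_d)$ in $\Pi$ depends only on the levels. Ramsey's theorem then gives levels $j_1>\dots>j_{K+1}$ on whose subsequences it depends only on the length.

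The nodes $(j_1,s_1)\cdots(j_d,s_d)$ with $d\le K+1$ and $s_i\in B_{j_i}$ form a complete $K$-ary tree. By Observation~\ref{o:injective} they give a copy of $T(K,D)$ for some $D\ni1$. This graph depends only on $D\cap\{1,\dots,K\}$ and contains $T(K-1,D)$. By K\H{o}nig's lemma, there is one set $D\ni1$ with $T(K,D)\in\cG_k$ for every $K$.

Call nonnegative integers $x<y$ adjacent if $y-x\in D$. There are no $m\ge1$ and $y_0<\dots<y_k$ such that
\begin{equation}\label{eq:periodic}
y_i\sim y_j\iff j-i\equiv1\pmod m\qquad\text{for all }i<j.
\end{equation}
Otherwise, for large $K$, the depths $y_0,\dots,y_k$ of $T(K,D)$ would contain $K_k$ (if $m=1$) or $T_{k,m}$ (if $m\ge2$).

The case $m=k$ shows that there is a longest increasing induced path $x_0<\dots<x_j$. Put $\ell=x_j-x_0\ge1$. For every $d\in D$, the integer $x_j+d$ must be adjacent to some $x_i$ with $i<j$. Thus $D$ meets $\{d+1,\dots,d+\ell\}$. Since $1\in D$, any $\ell$ consecutive positive integers include an element of $D$.

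Split the nonnegative integers into consecutive blocks of length $\ell$. Each integer has a neighbor in every later block. By Ramsey's theorem there are infinitely many blocks, any two of which are joined in the same way. Describe this way by a digraph on the $\ell$ positions, with an arc $p\to p'$ if position $p$ of an earlier block is adjacent to position $p'$ of a later one. Every position has an outgoing arc. Hence there is a shortest directed cycle $p_0,\dots,p_{m-1}$, possibly a loop, and it spans no other arcs. Taking $y_i$ to be position $p_{i\bmod m}$ of the $i$-th chosen block gives~\eqref{eq:periodic}, a contradiction.
\end{proof}

We fix these $H$ and $b$. All towers from now on have branching $b$.

\section{Construction of the template}\label{sec:template}

\boldsection{Intuition.}
We call a random vertex concentrated if a single neighborhood contains it with substantial probability. First we identify \emph{cheap} random steps along edges, and show that they preserve concentration. Then we take a highest possible random tower in which all steps towards the root are cheap. If one vertex were close to many mutually independent copies of this tower, cheap steps would show that their roots are concentrated. We could then build a higher tower.

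\subsection{Capacity and cost}

A \emph{measure} on a host $F$ is a nonnegative weighting of $V(F)$. An \emph{extension} of $F$ is a host that contains $F$ as an induced subgraph. The \emph{capacity} of a measure $\mu$ on $F$ is
\[
\capa(\mu)=\max\{\mu(N(c)) : c\text{ is a vertex of an extension of }F\}.
\]
The maximum exists because $V(F)$ has finitely many subsets.

Let $M$ be the number of nodes of the complete $4^k$-ary tree of height $k+1$, and put $\eps=1/(4M^2)$. Define $\|\mu\|_0=0$ and
\[
\|\mu\|_{i+1}=\inf\ \capa\Bigl(\sum_{u\in\supp\mu}\mu(u)P_u\Bigr).
\]
The infimum is over all choices of probability measures $P_u$ on $F$ such that $P_u$ is supported on $N(u)$ and $\|P_u\|_i\le\eps$. It is $\infty$ if there is no such choice.

Capacity is monotone, positively homogeneous and subadditive. By induction, so is every $\|\cdot\|_i$. For subadditivity, given choices $P_u$ for $\mu$ and $P'_u$ for $\mu'$, use their average with weights $\mu(u)$ and $\mu'(u)$. Also, none of these quantities increases when a measure is carried to another host by a copy of $F$.

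\begin{lemma}\label{l:rank}
Every probability measure $\mu$ supported on the neighborhood of a vertex $v$ of a host has $\|\mu\|_k>\eps$.
\end{lemma}

\begin{proof}
Otherwise we map the complete $4^k$-ary tree of height $k+1$ to the host at random. The root goes to $v$, and its children are sampled independently from $\mu$. Suppose that a node was sampled from a measure $\nu$ with $\|\nu\|_i\le\eps$, where $i\ge1$, and that its image is $u$. Then its children are sampled independently from $P_u$. Here $(P_u)$ is a fixed choice for $\nu$ with $\|P_u\|_{i-1}\le\eps$ and $\capa(\sum\nu(u)P_u)\le2\eps$.

Let $y$ have depth at least two, and let $x$ lie outside the subtree rooted at the parent of $y$. Conditioned on everything outside that subtree, $y$ has a law of capacity at most $2\eps$. So $\Pr[x\sim y]\le2\eps$. This covers all pairs of nodes except siblings and parent--child pairs. With positive probability, none of the covered pairs is adjacent.

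The host has no $K_k$, so by Ramsey's theorem any $4^k$ siblings include $k$ pairwise nonadjacent ones. Keep these, starting from the root. Observation~\ref{o:injective} gives a copy of $T_{k,k}$, a contradiction.
\end{proof}

Call $i$ \emph{low} if there are probability measures supported on neighborhoods in hosts with arbitrarily small $\|\cdot\|_i$. Then $0$ is low and $k$ is not. Fix a low $r$ such that $r+1$ is not low, and write $\|\cdot\|=\|\cdot\|_r$. We call this the \emph{norm}. There is $\eps_0\in(0,\eps]$ such that
\begin{equation}\label{eq:top}
\|\mu\|_{r+1}\ge\eps_0\,\mu(N(c))\qquad\text{whenever $\mu$ is supported on a neighborhood $N(c)$ in a host.}
\end{equation}

The capacity and the norm of a random vertex are those of its law. For a random pair $(x,y)$ of adjacent vertices with law $\pi$, define
\[
\cost(x\to y)=\sum_u\|\pi(u,\cdot)\|.
\]
The following rules are immediate, and we use them freely.
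\begin{compactitem}
\item The cost of a mixture of laws is at most the average of their costs.
\item If $\pi\le C\pi'$, then the cost of $\pi$ is at most $C$ times the cost of $\pi'$.
\item If $\pi\le C\,\mu\otimes\nu$ for probability measures $\mu,\nu$, then the cost of $\pi$ is at most $C\|\nu\|$.
\end{compactitem}

\begin{lemma}\label{l:step}
Every random pair $(x,y)$ of adjacent vertices of a host satisfies
\[
\capa(y)\ge\eps_0\capa(x)-\cost(x\to y).
\]
\end{lemma}

\begin{proof}
Pass to an extension in which a vertex $c$ attains $\capa(x)$. This increases neither $\capa(y)$ nor the cost. Let $\mu$ be the law of $x$, and let $U$ be the set of $u\in N(c)\cap\supp\mu$ with $\|\pi(u,\cdot)\|\le\eps\mu(u)$. Then $\mu(U)\ge\capa(x)-\cost(x\to y)/\eps$. The measures $P_u=\pi(u,\cdot)/\mu(u)$ are admissible in the definition of $\|\mu|_U\|_{r+1}$. By~\eqref{eq:top},
\[
\capa(y)\ge\|\mu|_U\|_{r+1}\ge\eps_0\mu(U)\ge\eps_0\capa(x)-\cost(x\to y).\qedhere
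\]
\end{proof}

\subsection{Dense pairs}

Next we show that a concentrated measure can be placed opposite a second copy of itself, with many edges between the two.

\begin{lemma}\label{l:dense}
For every $\alpha\in(0,1]$ there is $\beta(\alpha)\in(0,1]$ with the following property. Let $\mu$ be a probability measure on a host $F$ with $\capa(\mu)\ge\alpha$. Then some host contains two copies of $F$, carrying images $\mu'$ and $\mu''$ of $\mu$, and nonempty sets $W'\subseteq\supp\mu'$ and $W''\subseteq\supp\mu''$ such that
\[
\mu''(N(u)\cap W'')\ge\beta(\alpha)\ \text{ for all }u\in W',\qquad
\mu'(N(w)\cap W')\ge\beta(\alpha)\ \text{ for all }w\in W''.
\]
\end{lemma}

\begin{proof}
After extending $F$, we may assume that $\mu(N(v))\ge\alpha$ for a vertex $v$ of $F$. Let $\mu_0$ be $\mu$ conditioned on $N(v)$. Put $C_0=1$ and $C_{h+1}=2^{1+|\Sigma_{h+1}|}C_h$, and let $\delta=(b|\Sigma_H|C_H)^{-2}$. We claim that, for some two copies of $F$ in a host, independent samples from the two images of $\mu_0$ are adjacent with probability at least $\delta$.

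Suppose not. For $h=0,\dots,H$ we construct a host $J_h$ with a random tower of height $h$ that has a fixed root $v_h$ and a fixed pattern. The law of each other node will be at most $C_h$ times a mixture of images of $\mu_0$ under copies of $F$. For $h=0$ take a single vertex.

For $h<H$, Lemma~\ref{l:limit}(c) gives a host $J_{h+1}$ containing $F$ in which every vertex of $F$ is the image of $v_h$ in a copy of $J_h$. So every vertex of $F$ is the root of a random tower. Sample $t_0$ at $v$. Independently for $s=1,\dots,b$, sample a vertex from $\mu_0$ and a tower $t_s$ at that vertex. By our supposition, a given node of $t_s$ and a given node of $t_{s'}$, where $1\le s<s'$, are adjacent with probability at most $C_h^2\delta$. Hence $t_1,\dots,t_b$ are pairwise anticomplete with probability at least $1/2$.

Condition on this event and on the most likely pattern of the join. This multiplies probabilities by at most $2^{1+|\Sigma_{h+1}|}$ and completes the step, with $v_{h+1}=v$. The case $h=H$ contradicts Lemma~\ref{l:tower}, which proves the claim.

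For the two copies in the claim, the adjacent pairs have $\mu'\otimes\mu''$-measure at least $\delta\alpha^2$. Put $\beta(\alpha)=\delta\alpha^2/3$. Start with $W'=\supp\mu'$ and $W''=\supp\mu''$, and repeatedly delete from either set a vertex that violates its inequality. The adjacent pairs lost have total measure at most $2\beta(\alpha)$, so both sets remain nonempty.
\end{proof}

We will also use a simple consequence of averaging. If a probability measure $\nu$ satisfies $\nu(N(u))\ge\beta$ for all $u\in W$, then
\begin{equation}\label{eq:average}
\text{every probability measure on $W$ gives mass at least $\beta$ to some $N(c)$ with $c\in\supp\nu$.}
\end{equation}

\subsection{A highest cheap tower}

A random tower in a host is \emph{$\zeta$-cheap} if every node has norm at most $\zeta$ and every step from a node to its parent has cost at most $\zeta$. A pattern is \emph{achievable} if there is $\alpha>0$ such that, for every $\zeta>0$, some $\zeta$-cheap random tower always has this pattern and has a root of capacity at least $\alpha$.

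The pattern of height $0$ is achievable because $r$ is low. No pattern of height $H$ or more is achievable. Fix an achievable pattern $(h,\Pi)$ with $h$ largest, and let $\alpha_0$ witness its achievability.

\begin{lemma}\label{l:selftouch}
For every $\alpha\in(0,1]$ there are $\theta,\zeta_1\in(0,1)$ with the following property. Let a $\zeta_1$-cheap random tower have pattern $(h,\Pi)$ and a root of capacity at least $\alpha$. Then two independent samples of it are joined by an edge with probability greater than $2\theta$.
\end{lemma}

\begin{proof}
Let $\beta=\beta(\alpha)$ and $\theta=\beta^2/(2b^2)$. Suppose that for every $\zeta>0$ there is a $\zeta$-cheap counterexample $\bt$. Apply Lemma~\ref{l:dense} to the law of its root. We get two copies $\bt',\bt''$, with root laws $\mu',\mu''$, and sets $W',W''$.

Sample $t_0$ from $\bt'$ conditioned on its root $u$ lying in $W'$. Then sample $t_1,\dots,t_b$ independently from $\bt''$ conditioned on the root lying in $N(u)$. Each of these conditions has probability at least $\beta$. So $t_1,\dots,t_b$ fail to be pairwise anticomplete with probability at most $\binom b2\cdot2\theta/\beta^2\le1/2$. Condition on their being pairwise anticomplete and on the most likely pattern of the join.

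The law of $(t_0,\dots,t_b)$ is now at most $C=2^{1+|\Sigma_{h+1}|}\beta^{-b-1}$ times the law of independent samples from $\bt',\bt'',\dots,\bt''$. Thus all norms, and the costs of all steps inside the $t_s$, are at most $C\zeta$. The step from the root of $t_s$ to the root of $t_0$ costs at most $C\|\mu'\|\le C\zeta$. So the join is $C\zeta$-cheap. Its root lies in $W'$ and has capacity at least $\beta$ by~\eqref{eq:average}.

Neither $C$ nor $\beta$ depends on $\zeta$. One of the finitely many patterns of height $h+1$ occurs for arbitrarily small $\zeta$. It is achievable, contrary to the choice of $h$.
\end{proof}

\boldsection{Choice of constants.}
The order of the following choices matters: $\zeta$ is chosen after all the other constants, and the graph $F$ after $\zeta$. Put
\[
\beta=\beta(\alpha_0),\qquad\alpha_1=\beta\eps_0^{h+3}/2,
\]
and let $\theta,\zeta_1$ be given by Lemma~\ref{l:selftouch} for $\alpha_1$. Put
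\[
Q=|\Sigma_h|,\qquad\eta=\frac{\theta}{Q^2},\qquad L=Q\Bigl\lceil\frac1\theta\Bigr\rceil,\qquad
\kappa=\frac{\beta^3}{L^2},\qquad\Delta=\Bigl\lceil\frac{2QL}{\eps_0\eta}\Bigr\rceil,
\]
\[
\zeta=\min\Bigl\{\zeta_1,\ \frac{\eta\beta\eps_0^{h+3}}{2(h+3)},\ \frac{\kappa\eps_0\eta}{2Q}\Bigr\}.
\]

\boldsection{Construction of $F$.}
Take a $\beta\zeta$-cheap random tower with pattern $(h,\Pi)$ whose root has capacity at least $\alpha_0$. Apply Lemma~\ref{l:dense} to the law of its root, and let $F$ be the resulting host. Let $\bt$ be the first copy of the tower, conditioned on its root lying in $W'$. Let $\mu$ be the law of the root of $\bt$, and let $\nu$ be $\mu''$ conditioned on $W''$. Then $\bt$ is $\zeta$-cheap, $\|\nu\|\le\zeta$, and
\begin{equation}\label{eq:dense}
\nu(N(u))\ge\beta\ \text{ for all }u\in\supp\mu,\qquad\mu(N(w))\ge\beta\ \text{ for all }w\in\supp\nu.
\end{equation}

\section{Coloring with templates}\label{sec:coloring}

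A \emph{template} in a graph $G$ is a copy $Z$ of $F$. It carries images $\bt_Z,\mu_Z,\nu_Z$ of $\bt,\mu,\nu$.

\begin{definition}\leavevmode
\begin{compactitem}
\item Templates $Z,Z'$ \emph{touch} if independent samples of $\bt_Z$ and $\bt_{Z'}$ are joined by an edge with probability greater than $\theta$. A family of templates is \emph{separated} if no two distinct members touch.
\item A vertex $y$ \emph{sees} $Z$ if $\Pr[y\sim\bt_Z(\sigma)]\ge\eta$ for some node $\sigma$.
\item Distinct templates $Z,Z'$ \emph{conflict} if there is a template $Y$ such that independent samples $x,y$ from $\mu_Y$ and $\nu_Y$, taken in one of the two orders, satisfy
\[
\Pr[x\sim y,\ x\text{ sees }Z,\ y\text{ sees }Z']\ge\kappa.
\]
\end{compactitem}
\end{definition}

Touching and conflict are symmetric. Touching, seeing, and whether a given $Y$ witnesses a conflict depend only on the subgraph induced by the vertices involved. Every template touches itself, by Lemma~\ref{l:selftouch} and $\capa(\mu)\ge\beta\ge\alpha_1$. If $Y$ touches $Z$, then some vertex of $Y$ sees $Z$, by averaging over the $Q^2$ pairs of nodes.

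\begin{lemma}\label{l:packing}
Let $\cZ$ be a separated family in a graph $G\in\cU$, and let $c\in V(G)$. Fewer than $L$ members of $\cZ$ are seen by at least one neighbor of $c$.
\end{lemma}

\begin{proof}
Suppose not. By restricting to the component of $c$, we may assume that $G$ is a host. There are a node $\sigma$, distinct templates $Z_1,\dots,Z_n\in\cZ$ with $n=\lceil1/\theta\rceil$, and vertices $y_a\in N(c)$ such that $\Pr[y_a\sim\bt_{Z_a}(\sigma)]\ge\eta$ for each $a$. Choose $a$ uniformly, and take the following random walk from $y_a$.
\begin{compactenum}
\item Sample $t$ from $\bt_{Z_a}$ conditioned on $y_a\sim t(\sigma)$, and step to $t(\sigma)$.
\item Follow parents in $t$ up to the root.
\item Step to a sample from $\nu_{Z_a}$ conditioned on being adjacent to the current vertex.
\item Step to a sample from $\mu_{Z_a}$ conditioned on being adjacent to the current vertex.
\end{compactenum}
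There are at most $h+3$ steps. Those in the first two items cost at most $\zeta/\eta$ each. By~\eqref{eq:dense}, the last two cost at most $\zeta/\beta$ each. The starting vertex lies in $N(c)$, so it has capacity $1$. By Lemma~\ref{l:step}, the final vertex has capacity at least
\[
\eps_0^{h+3}-(h+3)\frac{\zeta}{\eta\beta}\ge\frac{\eps_0^{h+3}}2.
\]
Its law is at most $\bar\mu/\beta$, where $\bar\mu$ is the average of the $\mu_{Z_a}$. Hence $\capa(\bar\mu)\ge\alpha_1$. The last two steps of the walk are what makes this bound independent of $\theta$.

The uniform mixture of the $\bt_{Z_a}$ is a $\zeta$-cheap random tower with pattern $(h,\Pi)$ and root law $\bar\mu$. Since $\cZ$ is separated, two independent samples of it are joined by an edge with probability at most $1/n+\theta\le2\theta$. This contradicts Lemma~\ref{l:selftouch}.
\end{proof}

\begin{lemma}\label{l:degree}
Let $\cZ$ be a separated family in a graph $G\in\cU$. Each $Z\in\cZ$ conflicts with fewer than $\Delta$ members of $\cZ$.
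\end{lemma}

\begin{proof}
Again we may assume that $G$ is a host. Let $Z$ conflict with $Z_1,\dots,Z_n\in\cZ$, where $n\ge1$. Choose $a$ uniformly. Sample $(x,y)$ in a template witnessing the conflict with $Z_a$, conditioned on the event that $x\sim y$, that $x$ sees $Z$, and that $y$ sees $Z_a$. Since $\|\mu\|,\|\nu\|\le\zeta$, we have $\cost(x\to y)\le\zeta/\kappa$.

The vertex $x$ always sees $Z$. So it is adjacent to a uniformly chosen node of an independent sample of $\bt_Z$ with probability at least $\eta/Q$. Thus $\capa(x)\ge\eta/Q$, and Lemma~\ref{l:step} gives $\capa(y)\ge\eps_0\eta/(2Q)$.

Now let $c$ be a vertex of an extension of $G$. By Lemma~\ref{l:packing}, the event $y\in N(c)$ is possible for fewer than $L$ values of $a$. Hence $\capa(y)<L/n$, and so $n<\Delta$.
\end{proof}

A counterexample to either lemma is contained in an induced subgraph of bounded size. By Lemma~\ref{l:limit}, we can fix $n$ so large that both lemmas hold for all $G\in\cC_n$ and the $F$-free members of $\cC_n$ form a tame class.

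Let a graph from $\cC_n$ be presented. Every neighborhood in it has clique number less than $\omega$. By the choice of $\omega$, for each vertex $z$ \Painter can maintain a proper online coloring $\varphi_z$ of $N(z)$ from a fixed finite palette. It starts when $z$ arrives, beginning with the neighbors already present. \Painter also runs the following algorithm.

\algobox{
\textbf{Algorithm \textsc{ColorByTemplates}:} Start with $\cZ=\emptyset$. After each arrival:
\begin{compactenum}
\item Extend $\cZ$ to a maximal separated family in the revealed graph.
\item While some $Z\in\cZ$ is uncolored or conflicts with a member of the same color, give $Z$ a color from $\{1,\dots,\Delta\}$ that is not used on any member conflicting with $Z$.
\item Let the state of a vertex $x$ be the set of all triples
\[
\bigl(\text{color of }Z,\ p,\ \varphi_{Z(p)}(x)\bigr),
\]
where $Z\in\cZ$ is seen by $x$, and $p\in V(F)$ satisfies $x\sim Z(p)$.
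\end{compactenum}
}

\begin{lemma}\label{l:algorithm}
The algorithm runs in polynomial time, uses a fixed finite set of states, and changes the state of each vertex a bounded number of times. At the end of each round, no template has all its vertices in the same state.
\end{lemma}

\begin{proof}
As $F$ is fixed, there are polynomially many templates, and the relations among them can be evaluated using fixed finite tables. There are finitely many possible triples.

Step~2 is possible by Lemma~\ref{l:degree}. A member of $\cZ$ needs recoloring only after it acquires a new conflict, and conflicts never disappear. So it is recolored at most $\Delta$ times. A vertex that sees a template has a neighbor, and Lemma~\ref{l:packing} applied to this neighbor shows that the vertex sees fewer than $L$ members. Hence its state changes at most $L(\Delta+1)$ times.

Suppose that all vertices of a template $Y$ have the same state. By maximality, $Y$ touches a member of $\cZ$, possibly itself. So some vertex of $Y$ sees a member, and the common state contains a triple $(\gamma,p,j)$. For each vertex $x$ of $Y$, choose a template $Z_x\in\cZ$ that puts this triple into the state of $x$.

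The vertices of $\supp\mu_Y$ see fewer than $L/\beta$ members in total. Indeed, choose one witnessing vertex for each member seen. By~\eqref{eq:dense} and~\eqref{eq:average}, some vertex is adjacent to the witnesses of at least a $\beta$ fraction of these members, and Lemma~\ref{l:packing} applies. The same bound holds for $\supp\nu_Y$.

Independent samples $x$ from $\mu_Y$ and $y$ from $\nu_Y$ are adjacent with probability at least $\beta$. Therefore some $Z,Z'\in\cZ$ satisfy
\[
\Pr[x\sim y,\ Z_x=Z,\ Z_y=Z']\ge\frac{\beta}{(L/\beta)^2}=\kappa.
\]
Both have color $\gamma$, so they do not conflict, and thus $Z=Z'$. But then two adjacent vertices of $N(Z(p))$ both have color $j$ under $\varphi_{Z(p)}$, which is impossible.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{l:algorithm} and~\ref{l:recolor}, the class $\cC_n$ is tame. This contradicts its construction. So the assumption made in Section~\ref{sec:limit} is false and $\cG_k$ is tame, which is the first assertion.

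For the converse, the case of $K_k$ is clear, so let $G$ contain $T_{k,m}$. We adapt the strategy for forests~\cite{Bean,GL88}. \Drawer builds a rooted forest in which each new vertex becomes the parent of some of the current roots, possibly none. The new vertex is presented as adjacent to its descendants at distance $1$ modulo $m$.

We show that \Drawer can obtain $q$ roots with distinct colors in a forest that has fewer than $2^q$ vertices, height less than $q$, and fewer than $q$ children per vertex. One vertex suffices for $q=1$. To pass from $q$ to $q+1$, play the strategy twice, on disjoint forests. If the two sets of $q$ colors differ, we have $q+1$ roots with distinct colors. Otherwise give the $q$ roots of the second play a common parent. Its color differs from those of the $q$ roots of the first play.

For $q=\lfloor k/2\rfloor$, every such forest fits into the complete $k$-ary tree of height $k$, with its roots at distinct nodes of depth $q$. So the presented graph is an induced subgraph of $T_{k,m}$, and \Drawer can complete it to $G$. Hence $\chi^O(G)\ge q$.
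\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:graphs}]
It suffices to find a function for each part. By Theorem~\ref{thm:main}, $\chi^O(G)\le q$ implies $G\in\cG_{2q+2}$.

(a) When a vertex arrives, find the least $k$ for which the revealed graph lies in $\cG_k$, and pass the vertex to the algorithm for $\cG_k$. Use disjoint palettes for different $k$. On a graph from $\cG_K$ this uses at most $f(2)+\dots+f(K)$ colors.

(b) Test membership in $\cG_{2q+2}$ by searching for its finitely many forbidden subgraphs. Members have $\chi^O\le f(2q+2)$ and nonmembers have $\chi^O>q$.

(c) Let $B$ be the number of ordered forests that the above strategy for $2q+2$ colors can produce. \Drawer presents $B$ disjoint forests, chosen independently and uniformly from this list. Given the coins of \Painter and the earlier forests, the next forest is the one that the strategy would produce with probability $1/B$. So \Painter uses at least $2q+2$ colors with probability at least $1-1/e$. Some fixed input therefore costs more than $q$ colors in expectation. For $k>q$ large enough in terms of $q$ alone, all these inputs fit into $T_{k,m}$. Thus $G\in\cG_k$ and $\chi^O(G)\le f(k)$.
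\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:classes}]
Each $\cT_m$ is triangle-free and has unbounded $\chi^O$, so the conditions in (a) and (b) are necessary. Conversely, suppose that $\cC$ contains no $\cT_m$. Then it omits some tree $T_{k_0,k_0}$, which is an induced subgraph of $T_{k,m}$ whenever $k,m\ge k_0$. For each of the finitely many $m<k_0$, it omits $T_{k,m}$ for all large $k$. Hence, for all large $k$, the $K_k$-free members of $\cC$ lie in $\cG_k$. The algorithm from Corollary~\ref{cor:graphs}(a) now proves sufficiency in both (a) and (b).

Next we show that no listed class contains another. This is clear for pairs involving the complete graphs. Also $\cT_m\not\subseteq\cT_\infty$ for finite $m$, because $\cT_m$ contains a cycle. Suppose that $\cT_{m'}\subseteq\cT_m$ with $m$ finite. Embed $T_{k,m'}$ in some $T_{K,m}$, where $k\ge m+2$ and $T_{k,\infty}$ means the plain tree.

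If a node of $T_{K,m}$ is adjacent to three of its ancestors, then every neighbor of the middle one is adjacent to one of the other two. In $T_{k,m'}$, on the other hand, a child of a node is adjacent to none of that node's siblings. So at most two non-leaf children of any node are mapped to ancestors of its image. We can therefore follow a path of $k-1$ edges down from the root whose image also descends, in steps of length $1$ modulo $m$. Along the image, the first chord from the top vertex spans $m+1$ edges. Hence $m'=m$.

For (c), let the forbidden graphs have at most $s$ vertices. The class $\cC$ contains a listed class exactly when no forbidden graph belongs to that class. This is easy to test for complete graphs and for forests. If no forbidden graph is a forest, both properties fail. Otherwise the forbidden forest belongs to $\cT_m$ for every $m\ge s$, and only the values $m<s$ remain. A graph on at most $s$ vertices belongs to $\cT_m$ if and only if it has a copy in $T_{2sm,m}$. To see this, take a copy in any $T_{K,m}$, add the lowest common ancestors of its vertices, and shorten the tree paths between these fewer than $2s$ nodes by multiples of $m$, to lengths between $1$ and $m$. So finitely many checks suffice.
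\end{proof}

\end{document}
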